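\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\P{\mathbb P}\def\T{\mathbb T}
\def\E{\mathcal E}\def\K{\mathcal K}\def\g{\mathfrak g}
\def\p{\partial}\def\bp{\bar\partial}\def\ep{\epsilon}\def\Xb{\overline X}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\FS}{FS}\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{K\"ahler-Ricci flow, the second degeneration, and the sharp rate of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the rate of convergence of the K\"ahler-Ricci flow on every Fano manifold, with no smoothness assumption on the limit. The $H$-functional converges exponentially if the second step of the Chen-Sun-Wang degeneration is trivial, and exactly like $t^{-2}$ otherwise. The flow itself performs this second step, at the scale $\log t$, and the result does not depend on the initial metric. The proof compares a Ding type energy with an explicit fibre integral and then uses finite dimensional results on tame plurisubharmonic functions.
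\end{abstract}

\tableofcontents

\section{Introduction}

On a Fano manifold $X$ the normalized K\"ahler-Ricci flow exists for all time. By the Hamilton-Tian conjecture, proved by Chen-Wang \cite{CW} and Bamler \cite{Ba}, it subconverges to possibly singular K\"ahler-Ricci solitons. Chen-Sun-Wang \cite{CSW} showed that the limit is unique and is reached by two algebraic degenerations. Han-Li \cite{HL} showed that the first degeneration and the limit depend only on $X$; see also \cite{DSz,BLXZ}. This paper is about the speed of convergence and about the second degeneration.

We first fix notation. For a positively curved metric $e^{-\phi}$ on $-K_X$, let $\MA(\phi)$ be the probability measure proportional to $(i\p\bp\phi)^n$, $n=\dim X$, and put
$$L(\phi)=-\log\int e^{-\phi},\quad \nu_\phi=e^{L(\phi)-\phi},\quad u=\log\frac{\MA(\phi)}{\nu_\phi},\quad H=-\int u\,\nu_\phi .$$
Along the flow $\dot\omega=\omega-Ric(\omega)$ the functional $H$ decreases to a limit $H_\infty$, which depends only on $X$ \cite{DSz}. We write $h(t)=H-H_\infty$ and normalize the potentials by
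\begin{equation}\label{flow}
\dot\phi_t=u+H_\infty,\qquad \omega_t=i\p\bp\phi_t .
\end{equation}

\begin{thm}[Chen-Sun-Wang \cite{CSW}]\label{csw}
The flow has a unique Gromov-Hausdorff limit. It is a $\Q$-Fano variety $X_\infty$ with a K\"ahler-Ricci soliton $\phi_\infty$, whose vector field $\Lambda$ may vanish. For suitable $r$ and $E=H^0(X_\infty,-rK_{X_\infty})^*$, a basis $\sigma$ of $H^0(X,-rK_X)$ embeds $X$ in $\P(E)$ so that $\Xb=\lim_{t\to\infty}e^{t\Lambda}X$ degenerates $\Lambda$-equivariantly to $X_\infty$.
\end{thm}

This theorem gives no rate, and its second degeneration comes from abstract invariant theory. Let $G\subset GL(E)$ be the identity component of $\Aut(X_\infty,\Lambda)$, with Lie algebra $\g$. Give $E$ the $L^2$ norm of the soliton, and for $g\in GL(E)$ put $\FS(g)=\frac1r\log|g\sigma|^2$. Our main result is

\begin{thm}\label{main}
Let $X$ be any Fano manifold and $\phi_t$ any solution of (\ref{flow}). The embedding can be chosen so that, for a Hermitian $\xi\in\g$ with $\lim_{s\to\infty}e^{s\xi}\Xb=X_\infty$,
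\begin{equation}\label{expansion}
\|\phi_t-\FS(e^{t\Lambda+(\log t)\xi})\|_{L^\infty}=o(\log t).
\end{equation}
Moreover:
\begin{enumerate}
\item[(I)] If $\Xb\not\cong X_\infty$, then $\xi\neq0$ and $C^{-1}t^{-2}\leq h(t)\leq Ct^{-2}$ for $t\geq1$.
\item[(II)] If $\Xb\cong X_\infty$, then $\xi=0$, the left side of (\ref{expansion}) is bounded, and $h(t)\leq Ce^{-ct}$.
\end{enumerate}
\end{thm}

To our knowledge, the earlier results of this kind assume that $X_\infty$ is smooth. Exponential convergence on manifolds carrying a soliton is studied in \cite{PSSW}. Sun-Wang \cite{SW} obtained a polynomial rate near a smooth K\"ahler-Einstein metric by the \L ojasiewicz-Simon method. The closest work is that of Lam \cite{Lam}, which builds on Chen-Sun \cite{CS}. For K-semistable $X$ with smooth $X_\infty$, Lam gives a full expansion in iterated logarithms, which in that case is finer than (\ref{expansion}). His proof uses Kuranishi theory on $X_\infty$. Theorem \ref{main} needs neither semistability nor smoothness, and in case (I) its bounds are optimal up to the constant.

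As an application we show that every unbounded term in the asymptotics, of whatever order, is an invariant of $X$.

\begin{thm}\label{two}
Any two solutions of (\ref{flow}) satisfy $\sup_t\|\phi_t-\phi_t'\|_{L^\infty}<\infty$.
\end{thm}

For K-semistable $X$ the analogue for the Mabuchi distance follows from \cite[Theorem 1.6]{Lam}. Theorems \ref{main} and \ref{two} make Theorem \ref{csw} canonical and effective.

\begin{cor}\label{cor}
(1) Every nonzero $s\in H^0(X,-krK_X)$ satisfies
$$-\log\sup_X|s|^2e^{-kr\phi_t}=a(s)\,t+b(s)\log t+o(\log t),$$
where $a(s),b(s)$ do not depend on the initial metric. The filtration of the anticanonical ring by $(a,b)$, ordered lexicographically, has the coordinate ring of $X_\infty$ as its graded ring.

(2) For suitable orthonormal bases of $H^0(X,-rK_X)$ in $L^2(e^{-r\phi_t}\nu_{\phi_t})$, the images of $X$ converge to $X_\infty$ in the Hilbert scheme at the rate $O(t^{-1/2})$.
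\end{cor}

We replace deformation theory by the function $\ell=-\log\int e^{-\FS}$ on a slice of the Hilbert scheme. A formula of Berndtsson \cite{Be1} shows that $\ell$ is comparable to a Ding type energy, with constants that depend only on $C^0$ bounds. The flow then behaves like a gradient flow of $\ell$. Section 2 contains the finite dimensional arguments, Section 3 proves Theorem \ref{main}, and Section 4 gives the applications. The positive constants $C,c$ may change from line to line.

\section{Finite dimensional results}

\subsection{Hermitian forms and a flag}\label{forms}

Fix a complex vector space $F_p$ with a flag $0=F_0\subset\dots\subset F_p$, numbers $\lambda_1<\dots<\lambda_p$, and a scale $m>0$. A tangent vector at a positive Hermitian form $x$ is an $x$-self-adjoint operator $Y$, and its geodesic is $x(e^{mtY}\cdot,\cdot)$. Let $\Lambda_x$ act by $\lambda_j$ on $F_j\cap F_{j-1}^\perp$, and let $x^t$ be the geodesic with velocity $\Lambda_x$. Normalize the trace by $\Tr e^{-\Lambda_x}=1$. The operator norm and $\|Y\|_2=(\Tr Y^2)^{1/2}$ define distances $d_\infty$ and $d_2$. For $t\geq0$,
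$$x^t(v,v)=\sum_j(e^{mt\lambda_j}-e^{mt\lambda_{j-1}})\operatorname{dist}_x(v,F_{j-1})^2\qquad(e^{mt\lambda_0}:=0),$$
so $x\mapsto x^t$ does not increase $d_\infty$. It does not increase $d_2$ either, since $d_2(x^t,y^t)$ is convex and bounded.

Define $B$, up to a constant, by $dB(Y)=\Tr(e^{-\Lambda_x}Y)$. It is a positive combination of the functions $\log\det x|_{F_j}$. So it is increasing, convex, and subharmonic along every family $x(e^{z\zeta}\cdot,e^{z\zeta}\cdot)$.

Given $x,y$ and $T>0$, let $V,V'$ be the initial and final velocities of the geodesic running from $x$ to $y^T$ in time $T$. Write $\Lambda=\Lambda_x$, $\Lambda'=\Lambda_{y^T}$, and set
$$\E_T(x,y)=T^2\Tr(e^{-V}-e^{-\Lambda})+T(B(y)-B(x)).$$
This will play the role of half the squared distance in the evolution variational inequality for gradient flows.

\begin{lem}\label{action}
Suppose $d_\infty(x,y)\leq\delta T$ with $\delta\leq1$.

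(1) We have $0\leq\E_T(x,y)\leq C\delta^2T^2$, and for $T'\geq T$,
$$e^{-C\delta}\E_T(x^{T'-T},y^{T'-T})\leq\E_{T'}(x,y)\leq e^{C\delta}\E_T(x,y).$$

(2) If $x$ moves with velocity $U$, $y$ moves with velocity $\Lambda_y$, and $0\leq\dot T\leq1$, then
$$\dot\E\leq T\Tr(e^{-U}(V-\Lambda))-B(y)+B(x)+C\delta\big(\E/T+T\|U-\Lambda\|_2^2\big).$$
Here $C$ depends only on bounds for $|\lambda_j|$ and $\|U\|_\infty$.
\end{lem}

\begin{proof}
The exponential map increases $d_\infty$ \cite{Bh}, so $\|V-\Lambda\|_\infty,\|V'-\Lambda'\|_\infty\leq\delta$. Put
$$\beta(A,A')=\Tr\big(e^{-A}-e^{-A'}+e^{-A'}(A-A')\big).$$
On bounded operators, Duhamel's formula shows that the Hessian of $\Tr e^{-A}$ is comparable to $\|Y\|_2^2$, and that its third derivative is at most $C\|Y_1\|_\infty\|Y_2\|_2\|Y_3\|_2$. Hence $\beta(A,A')$ is comparable to $\|A-A'\|_2^2$, and $\beta(A',A)=(1+O(\|A-A'\|_\infty))\beta(A,A')$. Convexity of $B$ gives
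$$T^2\beta(V,\Lambda)\leq\E\leq T^2\beta(V',\Lambda').$$
This proves the first claim. It also shows that
$$e_1=T\beta(\Lambda,V)-\E/T\quad\text{and}\quad e_2=\E/T-T\beta(\Lambda',V')$$
are at most $C\delta\E/T$.

If the endpoints $x,y^T$ move by $Y,Y'$, then $T\Tr e^{-V}$ changes by $\Tr(e^{-V}Y)-\Tr(e^{-V'}Y')$. It follows that $\p_T\E=e_2$, and that in (2)
$$\dot\E=TI+e_1+e_2+\dot Te_2,\qquad I=\Tr\big((e^{-V}-e^{-\Lambda})(U-\Lambda)\big).$$
For $U=\Lambda$ and $\dot T=-1$ this formula reads $\dot\E=e_1$. Since $\delta$ may be taken proportional to $1/T$, integration gives (1).

The first three terms on the right of (2) add up to $TI'+T\beta(V,\Lambda)-\E/T$, where $I'=\Tr((e^{-U}-e^{-\Lambda})(V-\Lambda))$. By the third derivative bound, $|I-I'|\leq C\delta(\|V-\Lambda\|_2^2+\|U-\Lambda\|_2^2)$. This proves (2).
\end{proof}

\subsection{Uniform decay along a contracting action}

Below, \emph{subanalytic} means globally subanalytic, and \emph{definable} refers to the o-minimal structure $\R_{an,\exp}$ \cite{DMM}. A \emph{constructible} function is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. Fibre integrals of subanalytic densities are constructible \cite{CLR}.

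\begin{prop}\label{decay}
Let $\eta$ be a diagonal matrix with negative integer entries, and let $Z\subset\C^d$ be an algebraic set invariant under $e^{\C\eta}$. Let $\ell:Z\to[0,\infty)$ be locally H\"older, subharmonic on holomorphic discs, invariant under $e^{i\R\eta}$, and zero exactly at $0$. If $e^{-\ell}$ is constructible, then there is $C$ such that $\ell(e^{C\eta}y)\leq\ell(y)/e$ for all $y\in Z$ with $|y|\leq1$.
\end{prop}

The point is the uniformity in $y$. We shall complexify a curve along which it fails and apply Liouville's theorem.

Let $\mathcal H$ be the ordered field of definable germs at $s=+\infty$. We write $f\asymp f'$ if $f/f'$ has a finite nonzero limit. By l'H\^opital's rule, a germ which is $O(s)$ has bounded derivative. Call a subfield $\K\supset\R$ of $\mathcal H$ \emph{closed} if it is stable under subanalytic functions and $\log$. The preparation theorem \cite{LR} gives the following.

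\medskip
\noindent\textbf{(P)} Let $A(\rho)$ be subanalytic with parameters in a closed $\K$. There are $c>0$ and finitely many positive $b_i\in\K$ with this property. If $\rho\in\mathcal H$ is positive and $\ep=\max_i\min(\rho/b_i,b_i/\rho)$ tends to $0$, then $A(\rho)=k\rho^\alpha(1+O(\ep^c))$. Here $k\in\K$ and $\alpha\in\Q$ depend only on the position of $\rho$ among the $b_i$.
\medskip

Call $f\in\mathcal H$ \emph{tame} if for each $a>0$ there are a subanalytic $F$ and a tuple $p$ of germs such that, for large $s$, $F(p(s),\zeta)$ is a holomorphic extension of $f(s+\zeta)$ to $|\zeta|<a$. Let $\mathcal O$ be the ring of germs that are $O(e^{Cs})$ for some $C$. Its maximal ideal $\mathfrak n$ consists of the germs that are $O(e^{-Cs})$ for all $C$. The next lemma is a variant of results of Wilkie \cite{Wi} and Kaiser-Speissegger \cite{KS}.

\begin{lem}\label{tame}
The tame germs form a closed field $\mathcal T$, and $\mathcal O=\mathcal T\oplus\mathfrak n$.
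\end{lem}

\begin{proof}
The nonconstant members of a definable family of holomorphic functions have bounded valency. By Cartwright's theorem \cite[Chapter 2]{Ha}, on a smaller disc each is bounded by a constant times the largest of a fixed number of its Taylor coefficients. By normality it is therefore bounded by a constant times its supremum on any fixed real interval.

So for tame $f\neq0$ the limit $\alpha=\lim f'/f$ is finite, and by Vitali's theorem $f(s+\zeta)/f(s)\to e^{\alpha\zeta}$ locally uniformly on $\C$. Hence $\mathcal T\subset\mathcal O$, and $\mathcal T$ is stable under field operations, roots, $\log$, and convergent power series in germs tending to $0$. Subanalytic functions are piecewise compositions of such operations \cite{DMM}, so $\mathcal T$ is closed. If $p\in\mathcal T$ is $O(s)$, then $p(s+\zeta)-p(s)$ is bounded on real intervals, hence on discs, so $e^p\in\mathcal T$.

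Let $\K\supset\mathcal T$ be a maximal closed field with $\K\cap\mathcal O\subset\mathcal T+\mathfrak n$. Suppose $p\in\K$ and $e^p\notin\K$. Then $p-\log k$ is not $O(s)$ for any positive $k\in\K$. Otherwise it would equal $p_0+\ep$ with $p_0\in\mathcal T$ and $\ep\in\K\cap\mathfrak n$, and $e^p=ke^{p_0}e^\ep$ would lie in $\K$. By (P), each element of the field $\{A(e^p)\}$ therefore has the form $ke^{\alpha p}(1+\ep)$ with $\ep\in\mathfrak n$, and $\alpha=0$ for elements of $\mathcal O\setminus\mathfrak n$. This field is closed and contradicts maximality. So $\K$ is stable under $\exp$. It contains $s$, hence $\K=\mathcal H$ by \cite{DMM}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
For $y\neq0$ the function $\ell(e^{x\eta}y)$ is convex in $x$ and decreases strictly to $0$. Put
$$\tau(y,s)=\inf\{x\geq0:\ell(e^{x\eta}y)\leq e^{-s}\},\qquad N(s)=\sup_{|y|\leq1}\big(\tau(y,s+1)-\tau(y,s)\big).$$
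Both are definable, and $O(s)$ by H\"older continuity. The function $\tau(\cdot,s)$ is subharmonic on discs: apply the maximum principle to $\ell(e^{p(\zeta)\eta}y(\zeta))$ for polynomials $p$. We must show that $N$ is bounded.

Suppose $N\to\infty$. Choose a definable $y(s)$ with $\tau(y(s),s)=0$ and $\tau(y(s),s+1)\geq N/2$. Apply the ring homomorphism $\mathcal O\to\mathcal T$ to its real coordinates. The new curve lies in $Z$, tends to $0$, is tame, and by H\"older continuity satisfies
\begin{equation}\label{bad}
\tau(y(s),s-1)=0,\qquad\tau(y(s),s+2)\geq N/2.
\end{equation}
The functions $v_s(\zeta)=\tau(y(s+\zeta),s)$ are subharmonic on larger and larger discs. Let $M_a(s)=\max_{|\theta|\leq a}v_s(i\theta)$. Since $M_a$ and $N$ have bounded derivatives,
\begin{equation}\label{square}
v_s\leq M_a+O(N)\ \text{ on }[-a,a]+i[-a,a],\qquad v_s=O(N)\ \text{ on }[-a,a].
\end{equation}

\emph{Step 1: countably many types.} Let $\K$ be the closed field generated by the parameters of $y$ for $a=1,2,\dots$. It contains the real coordinates of every $y(s+i\theta)$. It has countably many $\asymp$-classes, because adjoining one germ raises the rational rank of the value group by at most one \cite[\S3]{DMM}, and only one logarithm has to be adjoined for each class.

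Put $f_\theta(x)=1-\exp(-\ell(e^{x\eta}y(s+i\theta)))$ and $\rho=e^{-x}$. Apply (P) to the arguments of the logarithms in $f_\theta$, and then to the coefficients of the resulting polynomial in $x$. Between finitely many $b_i\in\K$ we obtain finite sums
$$f_\theta(x)=\sum_jk_je^{-\alpha_jx}x^j(1+o(1)),\qquad k_j\in\K .$$
The \emph{type} of $\theta$ is the list of the $\alpha_j$ and of the classes of the $b_i$ and $k_j$. There are countably many types. Let $N'\to\infty$ be any germ. Outside a finite set of $\lambda>0$, the dominant terms at $x=\lambda N'$ have a common $\alpha_j$. So, piecewise in $\lambda$,
\begin{equation}\label{type}
f_\theta(\lambda N')\sim ke^{-\alpha\lambda N'}Q(\lambda).
\end{equation}
Here $Q$ is a nonzero real polynomial, and $\alpha$ and the class of the germ $k$ depend on $\theta$ only through its type.

\emph{Step 2: $M_a=O(N)$ for all $a$.} On a bounded range of $\theta$, the local maximum values of $v_s(i\theta)$ are given by finitely many germs. Each $M_a$ is one of these or is $v_s(\pm ia)$. So there are arbitrarily large $a_1<a_2$ such that either $M_{a_1}=M_{a_2}$, or $M_{a_j}=v_s(i\theta_j)$ with $\theta_1,\theta_2$ of the same type.

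Suppose $M_{a_2}/N\to\infty$. Changing a level of $\ell$ by a bounded factor changes $\tau$ by $O(N)$. Thus (\ref{type}) with $N'=M_{a_2}$ shows $M_{a_1}\sim M_{a_2}$ in the second case as well. But (\ref{square}) and the two constants theorem on the half squares give $M_{a_1}\leq(1-c)M_{a_2}$. This is a contradiction.

\emph{Step 3.} By Step 2, $U=\lim v_s/N$ is locally bounded on $\C$, and agrees with a subharmonic function off a polar set. Also
$$U(\sigma+i\theta)=\lim\tau(y(s+i\theta),s-\sigma)/N.$$
As $\sigma\to-\infty$ this increases to $W(\theta)=\sup\{\lambda:e^sf_\theta(\lambda N)\not\to0\}$, where $\sup\emptyset=0$.

Since $U$ is finite, $\lim_se^sf_\theta(\lambda N)$ tends to $0$ as $\lambda\to\infty$. If $W(\theta)$ were infinite, (\ref{type}) would make this limit a nonzero polynomial for large $\lambda$. So $W$ is finite. It depends only on the type and is definable on bounded intervals, so it takes finitely many values on each of them. Being a locally bounded increasing limit of subharmonic functions, it agrees almost everywhere with a convex function of $\theta$, which must be constant. Hence $U$ is bounded above off a polar set, and is constant off a polar set by Liouville's theorem. But by (\ref{bad}), $U=0$ on $[1,\infty)$ and $U\geq1/2$ on $(-\infty,-2]$.
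\end{proof}

\subsection{The optimal direction}

Let $G=K^\C$ be a connected reductive group. An invariant inner product on $i\,Lie(K)$ defines $|ke^\zeta|=|\zeta|$ for $k\in K$, and the nonpositively curved distance $d(g,g')=|g'g^{-1}|$ on $K\backslash G$. In this subsection $\ell:G\to(0,\infty)$ is continuous, definable, plurisubharmonic and left $K$-invariant. We assume that for some $\eta\in i\,Lie(K)$,
\begin{equation}\label{hyp}
|\log\ell(g)-\log\ell(g')|\leq C(1+d(g,g')),\qquad\ell(e^{s\eta})\leq Ce^{-cs}\quad(s\geq0).
\end{equation}
We show that on large scales $\log\ell$ looks like a Kempf-Ness function.

\begin{prop}\label{convex}
For each $\ep>0$ there are a convex Lipschitz function $\kappa$ on $K\backslash G$ and a constant $C$ such that $\kappa(g)\geq\min(\log\ell(g),0)-\ep|g|-C$ for all $g$, and $\kappa(g)\leq\log\ell(g)+\ep|g|+C$ whenever $\ell(g)\leq1/C$.
\end{prop}

\begin{proof}
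Let $\Omega_s=\{\ell\leq e^{-s}\}$ and $g\notin\Omega_s$. On a Stein manifold the plurisubharmonic and holomorphic hulls agree. So for large $R$ there is a regular function $F$ with $|F(g)|>\sup|F|$, the supremum being over $\Omega_s\cap\{|\cdot|\leq R\}$. The power $F^j$ has polynomially many isotypic components, and the projections onto them have polynomially bounded norm. We may thus assume $F=\operatorname{tr}(\pi(\cdot)M)$, with $\pi$ irreducible of highest weight $\varpi\neq0$.

Let $\psi(g')=|\varpi|^{-1}\log\sup_{k\in K}|F(kg')|$, minus its value at $g$. The supremum here is within a factor $\dim\pi$ of the Hilbert-Schmidt norm $\|\pi(g')M\|$. By Schur orthogonality, the mean of $\|\pi(akg')M\|^2$ over $k$ is $\|\pi(a)\|^2\|\pi(g')M\|^2/\dim\pi$. Therefore, uniformly in $\pi$,
$$|\psi(g')-\psi(g'')|\leq C(1+d(g',g'')),\qquad\sup_{|a|\leq\rho}\psi(ag')\geq\psi(g')+c\rho-C.$$
The functions $\psi$ are convex, so they have a limit along a sequence $R\to\infty$. The limit is plurisubharmonic, $\psi(g)=0$, and $\psi\leq0$ on $\Omega_s$. By (\ref{hyp}) and the last display, $\psi\leq C-c_0\sigma$ on $\Omega_{s+\sigma}$, for a fixed $c_0>0$.

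Now fix a large $j$. As in Demailly's approximation, H\"ormander's estimate gives a holomorphic $F$ with
$$F(g)=1,\qquad|F(g')|\leq C_je^{j\psi(g')+Ad(g,g')},$$
where $A$ does not depend on $j$. By its growth, $F$ lies in a finite dimensional space of regular functions that depends only on $j$. Put $\|F\|_s=\sup_{\Omega_s}|F|e^{-A|\cdot|}$. Then
\begin{equation}\label{peak}
\|F\|_{s+\sigma}\leq C_je^{A|g|-c_0j\sigma}\qquad(\sigma\geq0).
\end{equation}

The subspace on which $\|\cdot\|_s$ is finite is the same for all $s\geq s_0$. On it the norms are definable and decreasing in $s$. They are at least $e^{-Cs}\|\cdot\|_{s_0}$, since $\Omega_s$ contains a unit ball at distance $O(s)$ from $1$. Replace them by the Hermitian norms given by their John ellipsoids. The logarithms of the eigenvalues are definable and $O(s)$, so they have limiting slopes and bounded derivatives. By monotonicity the norms at $s$ and $s+1$ are then a bounded distance apart. Kaimanovich's criterion \cite{Ka} says that a sequence with sublinear steps and limiting slopes stays within $o(s)$ of a geodesic ray. So there are a basis $F_i$ and numbers $v_i$ with
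$$\Big\|\sum a_iF_i\Big\|_s=e^{o(s)}\max|a_i|e^{-v_is},$$
uniformly in the $a_i$. Set
$$\kappa(g)=\max_{v_i\geq c_0j}\ v_i^{-1}\log\sup_{k\in K}|F_i(kg)|.$$
Taking $s=-\log\ell(g)$ gives the upper bound, with $\ep=2A/(c_0j)$. For the lower bound take $s=\max(s_0,1-\log\ell(g))$. By (\ref{peak}), $F$ involves only those $F_i$ with $v_i\geq c_0j$, and $|a_i|\leq C_je^{A|g|+v_is+o(s)}$. Now use $F(g)=1$.
\end{proof}

\begin{thm}\label{direction}
There is $\xi\neq0$ with $\log\ell(e^{s\xi})=-s+o(s)$ and the following property. Let $\gamma_s\in G$ satisfy $|\gamma_s|=O(s)$ and $\ell(\gamma_s)\leq Ce^{-s}$. Suppose that
$$d(\gamma_{\alpha s},p_s)\leq d(\gamma_s,p_s)+o(s)$$
whenever $1<\alpha<2$, $|p_s|=O(s)$ and $\ell(p_s)\leq e^{-\alpha s}$. Then $d(\gamma_s,e^{s\xi})=o(s)$.
\end{thm}

\begin{proof}
By (\ref{hyp}), $a=\limsup_{|g|\to\infty}-\log\ell(g)/|g|$ is positive and finite. Let $\xi$ be a limiting direction of a sequence realizing it, scaled so that $|\xi|=1/a$. Convexity of $\kappa$ along the segments from $1$ to this sequence gives $\log\ell(e^{s\xi})=-s+o(s)$, after letting $\ep\to0$.

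For a unit speed ray $c$ with Busemann function $b_c$, the function $d(q,c(x))^2-x^2$ is convex, so
\begin{equation}\label{cat}
d(q,c(x))^2\leq d(q,c(0))^2+2xb_c(q)+x^2.
\end{equation}
Let $b$ be the Busemann function of the ray $e^{s\xi}$, and let $c$ be the asymptotic ray from $\gamma_s$. Then $b_c(1)=-b(\gamma_s)$. Each $\kappa$ has the same asymptotic slope on both rays. Hence, for fixed $M$, we have $\log\ell(c(Ms|\xi|))\leq-(M+1)s+o(s)$, and so $|c(Ms|\xi|)|\geq(M+1)s|\xi|-o(s)$. Put $q=1$ in (\ref{cat}) and let $M\to\infty$. We get $b(\gamma_s)\leq-s|\xi|+o(s)$.

Now use the hypothesis with $p_s=e^{(\alpha s+o(s))\xi}$, and (\ref{cat}) for the ray starting at $e^{s\xi}$. This gives
$$d(\gamma_{\alpha s},e^{\alpha s\xi})^2\leq d(\gamma_s,e^{s\xi})^2+(\alpha-1)^2s^2|\xi|^2+o(s^2).$$
So $\rho=\limsup d(\gamma_s,e^{s\xi})/s$ satisfies $(\alpha^2-1)\rho^2\leq(\alpha-1)^2|\xi|^2$. Let $\alpha\to1$.
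\end{proof}

\section{Asymptotics of the flow}

\subsection{A general discussion}

Let $\Phi$ be a smooth family of metrics on $-K_X$ parametrized by $z\in\C$ near $0$. For a $(1,0)$ vector field $v$ on $X$ write $\dv_\Phi v=\p_iv^i-v\Phi$ and $W=\p_z+v$. Integration by parts gives, at $z=0$,
\begin{align}
\int|\dv_\Phi v|^2\nu_\Phi&=\int\big(\Phi_{v\bar v}+\p_{\bar j}v^i\,\overline{\p_{\bar i}v^j}\big)\nu_\Phi,\label{bochner}\\
L(\Phi)_{z\bar z}+\Var_{\nu_\Phi}(\p_z\Phi-\dv_\Phi v)&=\int\big(\Phi_{W\bar W}+\p_{\bar j}v^i\,\overline{\p_{\bar i}v^j}\big)\nu_\Phi.\label{hess}
\end{align}
The last term of these integrands has absolute value at most $|\bp v|_\omega^2$, for any K\"ahler form $\omega$. It equals $|\bp v|^2_\omega$ if $v$ is the $(1,0)$ gradient $\nabla f$ of a complex function with respect to $\omega$. We can always solve $\dv_\Phi\nabla f=\p_z\Phi+\text{const}$. For this $v$ we obtain Berndtsson's formula \cite{Be1}
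\begin{equation}\label{bern}
L(\Phi)_{z\bar z}=\int(\Phi_{W\bar W}+|\bp v|_\omega^2)\,\nu_\Phi .
\end{equation}
In particular $L$ is subharmonic along plurisubharmonic families. What matters for us is that $\omega$ need not be related to $\Phi$.

Let $m=kr$ and $E_k=H^0(X,-mK_X)^*$. A Hermitian form $x$ on $E_k$ defines $\FS(x)=\frac1m\log x(\sigma^k,\sigma^k)$, and we write $L(x)=L(\FS(x))$. Fix a smooth convex function $\rho$ with $\rho(a)=\max(a,0)$ for $|a|\geq1$, and put $M(a,b)=b+\rho(a-b)$.

\begin{lem}\label{compare}
Let $\Phi$ be a plurisubharmonic family, and suppose that $\phi=\FS(x)$ satisfies $\phi\geq\Phi-A$ and $L(\phi)\leq L(\Phi)+A$ at $z=0$. Then there are $v$ and $\zeta\in\mathfrak{gl}(E_k)$ such that the family $\phi=\FS(x(e^{z\zeta}\cdot,e^{z\zeta}\cdot))$ satisfies, at $z=0$,
$$L(M(\phi,\Phi))_{z\bar z}+\int\big(\phi_{W\bar W}+\Phi_{W\bar W}+|W(\phi-\Phi)|^2\big)\nu_\phi\leq C\,L(\Phi)_{z\bar z}.$$
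The constant $C$ depends only on $A$.
\end{lem}

\begin{proof}
Put $\Theta=M(\phi,\Phi)$. Then $\nu_\Theta\leq C\nu_\phi\leq C^2\nu_\Phi$. Take $v$ from (\ref{bern}) with $\omega=i\p\bp\phi$. The bundle $T\P(E_k)|_X$ is Nakano semipositive. By H\"ormander's estimate, $-v$ therefore differs from a holomorphic section of it by a section of squared norm at most $\int|\bp v|^2\nu_\phi$. Since $H^1(X,\mathcal O_X)=0$, the Euler sequence shows that this holomorphic section comes from some $\zeta$. Thus $\int\phi_{W\bar W}\nu_\phi\leq\int|\bp v|^2\nu_\phi$.

The function $W(\phi-\Phi)$ differs from $\p_z\phi-\dv_\phi v$ by a constant. By (\ref{hess}) for the family $\phi$, its variance is at most $2\int|\bp v|^2\nu_\phi$. Adding a scalar to $\zeta$ makes its mean zero. Finally, $\Theta_{W\bar W}\leq\phi_{W\bar W}+\Phi_{W\bar W}+C|W(\phi-\Phi)|^2$, and we apply (\ref{hess}) to $\Theta$.
\end{proof}

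\subsection{The function $\ell$}

We recall the precise form of Theorem \ref{csw} from \cite[\S\S2--3]{CSW}. We may assume that $X_\infty$ is projectively normal. The group $G$ is the complexification of $K=G\cap U(E)$ \cite{BW}. There are matrices $A_i$ commuting with $\Lambda$ with the following properties.
\begin{itemize}
\item $A_iA_{i-1}^{-1}\to e^\Lambda$ up to scalars, and $\osc(\phi_t-\FS(A_i))\leq C$ for $t\in[i,i+1]$.
\item Up to unitary matrices commuting with $\Lambda$, both $A_iX$ and $A_i\Xb$ converge to $X_\infty$. In these embeddings the flow on $[i,i+1]$ converges to a soliton flow generated by $\Lambda$, smoothly on the regular part.
\end{itemize}
Consecutive points $A_i\Xb$ approach each other, so we may absorb the unitary matrices in the $A_i$.

Embed the Hilbert scheme in some $\P(V)$, and let $\P(V')$ be the component of the $\Lambda$-fixed locus through $X_\infty$. Write the centralizer of $\Lambda$ in $\mathfrak{gl}(E)$ as $\C\oplus\g\oplus\mathfrak m$. Choose a $G$-invariant linear subspace $S\subset\P(V')$ through $X_\infty$ such that $(\zeta,y)\mapsto e^\zeta y$ is a local isomorphism $\mathfrak m\times S\to\P(V')$.

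Write $A_i\Xb=e^{\zeta_i}y_i$ and $a_i=e^{-i\Lambda}e^{-\zeta_i}A_i$. Then $a_ia_{i-1}^{-1}$ tends to the identity up to scalars and maps $y_{i-1}$ to $y_i$. By the local isomorphism it lies in $\C^*G$ for large $i$. Replace $X$ by $a_{i_0}X$ with $i_0$ large. We get $\Xb\in S$ and elements $g_t\in G$ with
\begin{equation}\label{gt}
\osc(\phi_t-\FS(e^{t\Lambda}g_t))\leq C,\qquad|g_t|=o(t),\qquad g_t\Xb\to X_\infty .
\end{equation}

Let $Y$ be the normalization of the closure of $G\cdot X$ in the $G$-invariant affine chart of $\P(V)$ centered at $X_\infty$. It has a unique closed orbit, which is a fixed point. Embed $Y$ in a representation of $G$, unitary for $K$, with this point at $0$. We denote by $X_y$ the variety over $y\in Y$, and regard $X$ and $\Xb$ as points of $Y$. Each $X_y$ degenerates to $X_\infty$, so it is normal and has the same Hilbert function.

By the Hilbert-Mumford criterion there is an integral Hermitian $\eta\in\g$ with $e^{s\eta}X\to0$. Let $P$ be the parabolic subgroup on which $e^{s\eta}ge^{-s\eta}$ stays bounded as $s\to\infty$, and let $Z$ be the closure of $P\cdot X$. Then $G=KP$, $Y=KZ$, and $\eta$ contracts $Z$ to $0$.

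On the smooth locus of the family, the line bundle $\mathcal O(1)+rK_{X_y}$ is trivial on the generic fibre. The fibres are integral, so it is pulled back from a $G$-line bundle on $Y$. The group acts trivially on the fibre at $0$, so this line bundle has an invariant section which is nonzero at $0$, hence everywhere. Thus the Fubini-Study metric $\FS$ defines measures $\mu_y=e^{-\FS}$ on all the $X_y$. After scaling $\sigma$ we have
$$\mu_{gX}=g_*e^{-\FS(g)},\qquad\mu_0(1)=1.$$
This defines $L$ on each $X_y$, compatibly with $G$. Put
$$\ell(y)=-\log\mu_y(1).$$

\begin{lem}\label{ell}
(1) For $\chi\in C^1(\P(E))$, the integrals of $\chi$ against $\mu_y$ and against $\MA(\FS)$ on $X_y$ are locally H\"older in $y$.

(2) The function $\ell$ is proper, and $\ell|_Z$ satisfies the hypotheses of Proposition \ref{decay}.

(3) $\ell(ay)\leq C\ell(y)$ for all $y\in Y$ and $a\in G$ with $|a|\leq1$.

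(4) If $\ell(y)\leq1$, and $\phi\geq\FS-A$ is a bounded plurisubharmonic metric on $X_y$ with $L(\phi)\leq A$, then $\phi\leq\FS+C(A)$.
\end{lem}

\begin{proof}
For $y\in P\cdot X$ the orbit of $\eta$ gives a special test configuration. On such a family the volume integrals are continuous at the central fibre \cite{Li}, so $\mu_{e^{s\eta}y}\to\mu_0$. Let $\chi(y,p)>0$ be smooth and $e^{i\R\eta}$-invariant, with $\FS-\log\chi$ plurisubharmonic in $(y,p)$. By (\ref{bern}), $-\log\mu_{e^{s\eta}y}(\chi)$ is convex in $s$. It converges, so it decreases, and
\begin{equation}\label{mono}
\mu_y(\chi)\leq\mu_0(\chi).
\end{equation}

(1) Let $J=\sum|j_i(y,p)|^2/|p|^{2e}$, where the $j_i$ are $\eta$-homogeneous equations, of degree $e$ in $p$, for the singular locus of the fibres. For small $\ep$ we may take $\chi=(J+\delta)^{-\ep}$ and let $\delta\to0$. Since $X_\infty$ is klt, we get $\mu_y(J\leq\rho)\leq C\rho^\ep$. By Fatou's lemma this holds on $Z$, and the action of $K$ extends it to $Y$. On $\{J\geq\rho\}$, \L ojasiewicz's inequality shows that nearby fibres are graphs over each other, with graphs and densities differing by $O(\rho^{-C}|y-y'|^c)$. Take $\rho$ to be a small power of $|y-y'|$. The same proof applies to $\MA(\FS)\leq C\mu_y$.

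(2) Apply (\ref{mono}) to $1\pm\delta\chi$. For every smooth $e^{i\R\eta}$-invariant $\chi$ on $\P(E)$ and every $y\in Z$ we get
\begin{equation}\label{cone}
|\mu_y(\chi)-\mu_0(\chi)|\leq C\|\chi\|_{C^2}\,\ell(y).
\end{equation}
Choosing $\chi\geq0$ with zero set $X_\infty$ shows that $\ell$ vanishes only at $0$. Convexity along $\eta$ then gives properness. Subharmonicity extends from the open orbit by continuity, and $e^{-\ell}$ is constructible by \cite{CLR}.

(3) Since $|\ell(ay)-\ell(y)|\leq C|a|$, we may assume $y\in Z$ and $\ell(y)\leq1$. We have $\mu_{ay}(1)=\mu_y(\chi_a)$ with $\chi_a=(|ap|/|p|)^{-2/r}$, and $\mu_0(\chi_a)=1$. The average of $\chi_a$ over $|a|\leq2$ is $K$-invariant. By (\ref{cone}) the average of $\ell(ay)$ is at most $C\ell(y)$. Now apply the mean value inequality to this nonnegative plurisubharmonic function of $a$.

(4) Otherwise there are $y_i\to y$ and $f_i=\phi_i-\FS+A\geq0$ with $\sup f_i\to\infty$. A subsequence of $f_i/\sup f_i$ converges on the regular part of $X_y$ to a bounded plurisubharmonic function, hence to a constant. The constant is positive by Lelong's mean value inequality at the maximum points. By (1), $L(\phi_i)\to\infty$, a contradiction.
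\end{proof}

Increasing $i_0$, we may assume $\ell(X)\leq1$. For $\zeta\in\mathfrak{gl}(E)$, let $\zeta\cdot y$ be the induced tangent vector to $\P(V)$, and let $\zeta^\perp$ be the normal part of its vector field along $X_y$. Applying $\zeta$ to the equations of $X_y$ gives, for $\ell(y)\leq1$,
\begin{equation}\label{normal}
|\zeta\cdot y|^2\leq C\int|\zeta^\perp|^2\mu_y .
\end{equation}
If $y\in G\cdot\Xb$ is near $0$ and $\zeta$ commutes with $\Lambda$, the choice of $S$ gives
\begin{equation}\label{transverse}
|\zeta_{\mathfrak m}|\leq C|\zeta\cdot y|.
\end{equation}
Suppose $\Xb\neq0$. For such $y$ in $Z$, the stabilizer in the centralizer of $\Lambda$ lies in $\C\oplus\g$ and does not contain $\eta$. By semicontinuity in the other weight spaces, $\dim\Aut(\Xb)<\dim\Aut(X_\infty)$. So $\Xb\cong X_\infty$ if and only if $\Xb=0$ in $Y$.

Put $\theta_\zeta=\frac2r\langle\zeta p,p\rangle/|p|^2$. The Hamiltonian of $\Lambda$ for $\phi_\infty$ is $u+H_\infty$, and $L$ is $G$-invariant. By invariance of Duistermaat-Heckman measures, $e^{H_\infty-\theta_\Lambda}\MA(\FS)$ is a probability measure on $X_\infty$ for which all $\theta_\zeta$, $\zeta\in\g$, have mean zero. From now on $|\zeta|$ is the $L^2$ norm of $\theta_\zeta$ for this measure.

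\subsection{Comparison with the energy}

In what follows $o(1)$ refers to $k\to\infty$ with all other data fixed, and constants do not depend on $k$. A different use of quantization for this flow appears in \cite{Hi}.

Let $E_k(y)\subset\operatorname{Sym}^kE$ be the span of $X_y$, with the induced form $q_y$. Let $q(g)$ be the pull-back of $q_{gX}$ to $E_k$, so that $\FS(q(g))=\FS(g)$. The weights of $\Lambda$, multiplied by $2/m$, define a weighted flag in $E_k$, to which we apply Section \ref{forms}. A form $x$ on $E_k$ induces a form $\bar x$ on the graded space $E_k(\Xb)$. Grading again by $\eta$ gives a form $\gr x$ on $E_k(0)$. Both are invariant under the compact torus $\T$ generated by $i\Lambda$. The function $L$ is convex and convergent along the two corresponding geodesic rays. Hence
\begin{equation}\label{Lmono}
L(x)\geq L(x^t)\geq L(\bar x)\geq L(\gr x).
\end{equation}

Let $x_k(\phi)$ be dual to the $L^2$ norm of $e^{-m\phi}$, taken with the measure $\MA(\phi)$ on $X$ and with $\mu_0$ on $X_\infty$. We use the standard facts that $\FS(x_k(\phi))\to\phi$ uniformly, that $d_\infty(x_k(\phi),q(g))\to\|\phi-\FS(g)\|_{L^\infty}$ (and likewise on $X_\infty$), and that $\FS(x)\leq\phi$ implies $x\leq x_k(\phi)$.

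Normalize $B$ on $E_k(0)$ by $B(x_k(\phi_\infty))=L(\phi_\infty)$, and on $E_k$ by $B(x)=B(\gr x)$. Our energy is
$$D(x)=L(x)-B(x).$$
For $g\in P$ we have $B(\gr g_*x)=B(x)-\chi_k(g)$ with a real character $\chi_k$. Since the $\theta_\zeta$ have mean zero, $\chi_k(g)=o(1)$.

We need the following from Berman-Witt Nystr\"om \cite[\S\S2--4]{BW}, for bounded $\T$-invariant plurisubharmonic metrics $\psi$ on $X_\infty$. If $\psi$ is continuous, $B(x_k(\psi))$ converges to the weighted Monge-Amp\`ere energy $\mathbf E(\psi)$. This energy is continuous along decreasing sequences. The soliton minimizes $L-\mathbf E$, which in our normalization means $L\geq\mathbf E$.

\begin{lem}\label{rays}
Let $g\in P$ and $\ell(gX)\leq1$.

(1) For $t\geq0$ we have $d_\infty(q(g)^t,q(e^{t\Lambda}g))\leq C$, and the same holds for the ray of $\eta$ on $\Xb$. Also $d_\infty(\gr q_{gX},q_0)\leq C$, and so $|B(q(g))|\leq C+o(1)$.

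(2) For each $A$ there are numbers $\ep_k\to0$, independent of $g$, with the following property. If $x\geq e^{-mA}q(g)$ and $L(x)\leq A$, then $L(\gr x)\geq B(x)-\chi_k(g)-\ep_k$.
\end{lem}

\begin{proof}
(1) Diagonalize $\Lambda$ and $\eta$, and choose a monomial order that refines first the weight of $-\Lambda$ and then that of $-\eta$. All the $X_y$, $y\in Z$, have the same initial ideal as $X_\infty$. Their reduced Gr\"obner bases have bounded coefficients when $\ell(y)\leq1$. Choose a weight $w$ which realizes the order on the finitely many monomials involved. For large $M$, no reduction step increases the norm $\sum|c_\alpha|M^{w\cdot\alpha}$ of a polynomial. So the quotient norm dual to $q_y$ is within a factor $C^k$ of the norm for which the standard monomials are orthonormal. For these diagonal norms the assertions hold with $C=0$.

(2) Put $x'=\gr g_*x$. By (1), (\ref{Lmono}) and Lemma \ref{ell}(4), $\FS(x')-\FS$ is uniformly bounded on $X_\infty$. Along any sequence $k\to\infty$ we may therefore assume that $\FS(x')\to\psi$ in $L^1$, and then $L(\gr x)=L(x')\to L(\psi)$. If $\psi'>\psi$ is continuous, invariant and plurisubharmonic, Hartogs' lemma gives $x'\leq x_k(\psi')$ for large $k$. Letting $\psi'$ decrease to $\psi$, we get $\limsup B(x')\leq\mathbf E(\psi)\leq L(\psi)$.
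\end{proof}

The next two propositions compare $D$ with $\ell$.

\begin{prop}\label{upper}
There is $C$ with the following property. If $g\in G$, $\ell(gX)\leq\ep$ and $0<\ep\leq1/C$, then for all large $k$ there is $x$ with $d_\infty(x,q(g))\leq C$ and $D(x)\leq C\ep$.
\end{prop}

\begin{proof}
We may assume $g\in P$. Put $g^s=e^{s\eta}g$ and $\Phi_s=\FS(g^s)$, so that $0\leq L(\Phi_s)\leq\ep$ for $s\geq0$. Add a constant to $\phi_\infty$ so that $x_k(\phi_\infty)\geq e^{2m}q_0$, and put $C_0=L(\phi_\infty)+1$. Let $C_1$ be the constant of Lemma \ref{compare} for $A=C_0+3$, and let $\ep'=2C_1\ep$. Define
$$F(s)=\min\big[L(M(\FS(x),\Phi_s))-(1-\ep')(B(x)-\chi_k(g^s))\big],$$
where the minimum is over the compact set $\{x\geq e^{-3m}q(g^s),\ L(x)\leq A\}$.

Extend $x_k(\phi_\infty)$ to $\operatorname{Sym}^kE$ and restrict it to $E_k(g^sX)$. These competitors show that $\limsup_{s\to\infty}F(s)\leq C_0\ep'$ for large $k$. By Lemma \ref{rays}(2), the bracket is at least $\ep'L(x)-\ep_k$. In particular $F$ is bounded below.

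Suppose $F(s)<(C_0+1)\ep'$. We claim that a minimizer $x$ is an interior point. The last bound gives $L(x)\leq C_0+2$. If $x-e^{-3m}q(g^s)$ is degenerate, replace $x$ by $x+e^{-3m}q(g^s)$. This at least doubles the determinant, so it raises $B$ by at least $c/(m\dim E_k)$. It raises $M(\FS(x),\Phi_s)$ by at most $e^{-m}$, since $M(a,b)=b$ for $a\leq b-1$. For large $k$ this contradicts minimality.

We may therefore use the family of Lemma \ref{compare} as a competitor at $s+\operatorname{Re}z$. Along it $B$ is subharmonic, and $\chi_k(g^s)$ is affine in $s$. So $F-C_1L(\Phi_s)$ has at each such $s$ a smooth upper barrier with nonpositive Laplacian. It is thus concave on the largest interval $(s_0,\infty)\subset(0,\infty)$ where $F<(C_0+1)\ep'$. Being bounded below, it is nondecreasing there, and hence $F\leq(C_0+\frac12)\ep'$.

The function $F$ is lower semicontinuous, and continuous where the minimizer is interior. So the bound extends to $s=0$. The minimizer at $s=0$ has $D(x)\leq C\ep$, and $d_\infty(x,q(g))\leq C$ by Lemma \ref{ell}(4).
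\end{proof}

\begin{prop}\label{lower}
For each $A$ there is $C$ with the following property. If $\ell(gX)\leq1/C$ and $d_\infty(x,q(g))\leq A$, then $\ell(g\Xb)\leq CD(x)+o(1)$.
\end{prop}

\begin{proof}
We exchange the roles of the two kinds of metrics. Again let $g\in P$ and $g^s=e^{s\eta}g$. Let $\Phi_s$ be the metrics on $\Xb$ given by the ray of $\eta$ from $\bar x$. By Lemma \ref{rays}, $|\Phi_s-\FS(g^s)|\leq C$, and the total decrease $\Delta$ of $L(\Phi_s)$ is at most $D(x)+o(1)$. For $0<\ep\leq1/2$ define, on $\Xb$,
$$F(s)=\inf_{a\in G,\ b\in\R}\big[L(\Theta)-(1-\ep)b\big],\qquad\Theta=M(\FS(ag^s)+b,\Phi_s).$$
Taking $a=1$ and $b$ large gives $\limsup F\leq C_0\ep$. The bracket is at least $(1-\ep)\ell(ag^s\Xb)+\ep L(\Theta)$.

Where the bracket is less than $(C_0+1)\ep$, we get $L(\Theta)\leq C$ and $|b|\leq C$. Lemma \ref{ell}(4) then bounds the operator norm of $a$. Every nonzero Hermitian element of $\g$ has a positive eigenvalue, so $|a|\leq C$. Thus a minimizer exists, and $y=ag^s\Xb$ is near $0$ by Lemma \ref{ell}(3).

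Transport everything to $X_y$, and extend the ray $\T$-invariantly to $\operatorname{Sym}^kE$. Let $\mathcal Q$ be the complex Hessian at the origin of
$$(z,\zeta)\mapsto L\big(M(\FS(e^\zeta)+b,\Phi_{s+\operatorname{Re}z})\big),\qquad\zeta\in\mathfrak{gl}(E).$$
It is semipositive and $\T$-invariant, and $\mathcal Q(0,\zeta)\leq C|\zeta|^2$.

Apply Lemma \ref{compare}, with $E_1$ in place of $E_k$, on the smooth fibres $e^{t\Lambda}ag^sX$, which tend to $X_y$. The integral terms in that lemma bound first $v$ and then $\zeta$, uniformly in $t$. By Lemma \ref{ell}(1) and (\ref{normal}), a limit $\zeta$ satisfies
$$\mathcal Q(1,\zeta)+|\zeta\cdot y|^2\leq C\,L(\Phi)_{z\bar z}.$$
Averaging over $\T$, we may assume that $\zeta$ commutes with $\Lambda$. By (\ref{transverse}) we may then discard $\zeta_{\mathfrak m}$. The remaining $\zeta\in\C\oplus\g$ gives competitors with $b$ harmonic in $z$.

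As before, $F-C_1L(\Phi_s)$ is concave where $F<(C_0+1)\ep$. If $\ep\geq2C_1\Delta$, it follows that $F(0)\leq(C_0+\frac12)\ep$. Then $\ell(ag\Xb)\leq C\ep$ with $|a|\leq C$, and Lemma \ref{ell}(3) finishes the proof. If $2C_1\Delta>1/2$ there is nothing to prove.
\end{proof}

\begin{lem}\label{distance}
Given $\ep$ and $A$ there is $C$ with the following property. Suppose $\ell(gX),\ell(g'X)\leq1/C$, $d=d(g,g')$ and $T\geq C(1+d)$. If $x,y$ are within $d_\infty$-distance $A$ of $q(g),q(g')$, then for large $k$,
$$|2\E_T(x,y)-d^2|\leq\ep d^2+C.$$
\end{lem}

\begin{proof}
The function $\ell$ decreases under $e^{t\Lambda}$. So by Lemmas \ref{action}(1) and \ref{rays}(1), it suffices to treat $T=(1+d)/\delta$ for a small fixed $\delta$. We may write $g'=e^\zeta g$ with $\zeta$ Hermitian. By Lemma \ref{rays}(1), $\E_T=T^2(\Tr e^{-V}-1)+O(T)$, where $V$ now refers to the geodesic from $q(g)$ to $q(e^{T\Lambda+\zeta}g)$.

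As $k\to\infty$, the spectral measure of $V$ converges to the law of the velocity of the Mabuchi geodesic between the corresponding metrics, and this law is the same at both ends \cite{Be2}. The path $\FS(e^{a(\Lambda+\zeta/T)}g)$, $0\leq a\leq T$, is a subgeodesic. So the velocity is at least $\theta_{\Lambda+\zeta/T}$ at the start and at most $\theta_{\Lambda+\zeta/T}$ at the end. Hence $\lim\Tr e^{-V}$ lies between the values of $\int e^{H_\infty-\theta_\Lambda-\theta_\zeta/T}\MA(\FS)$ on two fibres near $X_\infty$. For $C$ large, both values are $1+d^2/(2T^2)+O(\delta^3)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use Perelman's bound $|u|+|\nabla u|+|\Delta u|\leq C$ \cite{ST} and the uniform Sobolev inequality \cite{Zh}. Both are uniform over compact families of initial metrics. They imply, for all $g$,
\begin{equation}\label{supbound}
\|\phi_t-\FS(g)\|_{L^\infty}\leq C+C\lim_kd_2(x_k(\phi_t),q(g)).
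\end{equation}
Indeed, the limit is a multiple of the Mabuchi distance \cite{Be2}. This distance bounds the $L^2$ norms of $\phi_t-\FS(g)$ for both Monge-Amp\`ere measures \cite{Da}. Then Moser iteration for $\omega_t$ gives the lower bound on $\phi_t-\FS(g)$, and Lelong's mean value inequality on $gX$ gives the upper bound.

Let $x(t)=x_k(\phi_t)$, with velocity $U$. We use the Bergman kernel expansion and the Toeplitz calculus \cite{MM}, on compact time intervals. They show that $U$ and $e^{-U}$ are, up to $o(1)$ in norm, the Toeplitz operators of $\dot\phi$ and $e^{-\dot\phi}$. Since $\Tr 1\to e^{H_\infty}$, we get
$$\Tr e^{-U}=1+o(1),\quad\Tr(e^{-U}U)=-h+o(1),\quad dL(Y)=\Tr(e^{-U}Y)+o(1)\|Y\|_\infty .$$
By (\ref{Lmono}), $dL(\Lambda_x)\leq0$. Hence, with $\beta$ as in Lemma \ref{action},
\begin{equation}\label{speed}
c\|U-\Lambda_x\|_2^2\leq\beta(\Lambda_x,U)=h+\Tr(e^{-U}\Lambda_x)+o(1)\leq h+o(1).
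\end{equation}
Also $\frac d{dt}B(x(t))=\beta(U,\Lambda_x)+o(1)$. Passing to a subsequence of $k$, we may assume that $D(x(t))$ converges locally uniformly to a function $D(t)$. By Lemma \ref{rays}(2),
\begin{equation}\label{D}
D\geq0,\qquad h\leq-\dot D\leq Ch .
\end{equation}
In particular $L(\phi_t)=L(\phi_0)-\int_0^th$ is bounded. So the oscillation in (\ref{gt}) may be replaced by the supremum norm.

\begin{prop}\label{evi}
Let $g,\ep$ be as in Proposition \ref{upper}, and let $y$ be the form given there. Let $t_0\leq t_1$ and $R=1+\|\phi_{t_0}-\FS(g)\|_{L^\infty}$. Suppose $\delta_0=R/T_0+T_0^{-1/2}\leq1/C$, and put $T(t)=T_0+(t-t_0)/4$. Then
\begin{multline*}
\E_{T(t_1)}(x(t_1),y^{t_1-t_0})+\frac12\int_{t_0}^{t_1}D\\
\leq(1+C\delta_0)\big(\E_{T_0}(x(t_0),y)+T_0D(t_0)+C\ep(t_1-t_0)\big)+o(1).
\end{multline*}
\end{prop}

\begin{proof}
The rays do not increase $d_2$. So (\ref{speed}) and (\ref{D}) give $d_2(x(t),y^{t-t_0})\leq C(R+\sqrt{t-t_0})$. By (\ref{supbound}) and Lemma \ref{rays}(1), the same bound holds for $d_\infty$. Thus Lemma \ref{action}(2) applies with $\delta=C(R/T+T^{-1/2})$.

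Convexity of $L$ and (\ref{Lmono}) give $T\Tr(e^{-U}V)\leq L(y)-L(x(t))+o(1)$. Moreover $B(y^t)=B(y)+o(1)$. Together with (\ref{speed}) this yields
$$\dot\E\leq C\ep-D+(1+C\delta_0)Th+C\delta\E/T+o(1).$$
Now integrate, using $\int\delta/T\leq C\delta_0$ and $\int Th\leq T_0D(t_0)+\frac14\int D$.
\end{proof}

First take $t_0=0$, $t_1=t$, $\ep=1/t$ and $g=e^{s\eta}$, where $s$ and $T_0$ are suitable multiples of $\log t$. By Lemma \ref{action}(1) the right side is $O(\log^2t)$. Since $D$ and $h$ decrease, for $t\geq2$ we get
\begin{equation}\label{rough}
D(t)\leq C\frac{\log^2t}t,\qquad h(t)\leq C\frac{\log^2t}{t^2}.
\end{equation}
Lemma \ref{distance} and (\ref{gt}) also give $|g_t|\leq C\log t$.

Next take $T_0=\sqrt{t_0}$ and $g=e^{t_0\Lambda}p$, where $|p|=O(\log t_0)$ and $\ell(p\Xb)$ is small. H\"older continuity gives $\ell(gX)\leq\ell(p\Xb)+Ce^{-ct_0}$. Applying Lemma \ref{distance} at both ends, we obtain the following.

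\medskip
\noindent$(*)$ Given $\ep$ and $M$ there is $C$ such that, if $C\leq t_0\leq t_1\leq t_0^M$, $|p|\leq M\log t_0$ and $\ell(p\Xb)\leq1/C$, then
$$d(g_{t_1},p)^2+\frac12\int_{t_0}^{t_1}D\leq(1+\ep)d(g_{t_0},p)^2+C+C(t_1-t_0)\ell(p\Xb).$$

\textbf{Case I}: $\Xb\not\cong X_\infty$. Put $\ell_t=\ell(g_t\Xb)>0$. By Proposition \ref{lower}, $\ell_t\leq CD(t)$ for large $t$. Multiplying $g_t$ by an element of $K$, we may assume $g_t\in P$.

By Proposition \ref{decay}, the point $p=e^{jC\eta}g_t$ satisfies $\ell(p\Xb)\leq e^{-j}\ell_t$. Then $(*)$ on $[t,2t]$ gives, for large $t$,
$$2tD(2t)\leq Cj^2+Ce^{-j}\,tD(t).$$
Fix $j$ with $Ce^{-j}\leq1/2$. It follows that $D(t)\leq C/t$, and so $h(t)\leq C/t^2$.

For the lower bound, Lemma \ref{ell}(3) gives $\ell_t\geq t^{-C}$. So we may apply $(*)$ with $p=g_t$ on $[t,t+1/\ell_t]$. On this interval $g$ moves a bounded distance, and hence $\ell$ changes by a bounded factor. Define $t_{j+1}=t_j+1/\ell_{t_j}$. For $t\in[t_{j+1},t_{j+2}]$ we get $\ell_t\geq c\ell_{t_j}\geq c/t$. By (\ref{D}),
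$$c/t\leq\int_t^\infty h\leq Mt\,h(t)+C/(Mt).$$
A large fixed $M$ gives $h(t)\geq c/t^2$.

Finally, the function $g\mapsto\ell(g\Xb)$ satisfies (\ref{hyp}). By $(*)$, Theorem \ref{direction} applies to $\gamma_s=g_{e^s}$. Together with (\ref{gt}) it gives (\ref{expansion}). Since $\ell(e^{s\xi}\Xb)\to0$, we have $e^{s\xi}\Xb\to X_\infty$.

\medskip
\textbf{Case II}: $\Xb\cong X_\infty$. We write $\varepsilon$ for any term of size $O(e^{-ct})$; for functions and tensors the size is measured in $L^2(\nu)$, $\nu=\nu_{\phi_t}$. The point $y_t=e^{t\Lambda}g_tX$ satisfies $|y_t|=\varepsilon$. Identify $X$ with $X_{y_t}$ and write $\phi_t=\FS+\psi$. Then $|\psi|\leq C$. The gradient estimate for holomorphic sections along the flow \cite{TZ} gives $|\nabla\psi|\leq C$ and $\omega_{\FS}\leq C\omega_t$.

Let $\Box=-\dv_{\phi_t}\nabla$. By (\ref{bochner}), $\|\bp\nabla f\|^2=\langle\Box(\Box-1)f,f\rangle$. So $\Box\geq1$ on functions of mean zero, which is Futaki's inequality. Since $\dot u=\Delta u+u+H$, we have
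$$\varrho^2:=-\dot h=\langle(\Box-1)(u+H),u+H\rangle .$$
Hence the vector field $v_0=\nabla\Box^{-1}(u+H)$ satisfies
\begin{equation}\label{v0}
\|\bp v_0\|\leq\varrho,\qquad\|v_0-\nabla u\|\leq\varrho .
\end{equation}
We also need, for every vector field $v$,
\begin{equation}\label{cln}
\|v\|+\|\dv_{\phi_t}v\|\leq C(\|v\|_{\FS}+\|\bp v\|).
\end{equation}
To see this, apply (\ref{bochner}) three times. The weight $\FS$ bounds $\dv_{\FS}v$. Next take $\Theta=\FS+b$, where $b=ae^\psi\leq1/2$. Then $\Theta_{v\bar v}\geq b|v|^2+b|v\psi|^2$ and $|\dv_\Theta v|^2\leq2|\dv_{\FS}v|^2+b|v\psi|^2$, which bounds $\|v\|$. Finally use the weight $\phi_t$.

Let $\mathfrak a\subset\mathfrak{gl}(E)$ be the Lie algebra of $\Aut(X_\infty)$, and let $v_\zeta$ be the vector field on $\P(E)$ with potential $\theta_\zeta$. For bounded $\zeta\in\mathfrak a$, the function $L(\FS(e^{2z\zeta}))$ is constant on $X_\infty$. By Lemma \ref{ell}(1), its first and second derivatives on $X_{y_t}$ are $\varepsilon$. So (\ref{bern}) with $\omega=\omega_t$ gives a function $f_\zeta$ of mean zero, linear in $\zeta$, with
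$$\|\nabla f_\zeta-v_\zeta\|_{\FS}+\|\bp\nabla f_\zeta\|=\varepsilon,\qquad f_\zeta+\varepsilon=\Box f_\zeta=\theta_\zeta+(\nabla f_\zeta)\psi+\varepsilon .$$
These relations persist when we project $f_\zeta$ onto the spectrum of $\Box$ in $[1,2]$. After this, $|f_\zeta|\leq C$ by (\ref{cln}) and Moser iteration.

We now repeat the proof of invariance of the Tian-Zhu integral. Differentiate
$$\int e^{-(1-a)\theta_\zeta-af_\zeta}\MA(\FS+a\psi)$$
in $a$ and integrate by parts. The two terms containing $(\nabla f_\zeta)\psi$ cancel, and the rest is $\varepsilon$. Therefore
\begin{equation}\label{tz}
\int e^{-f_\zeta}\MA(\phi_t)=\mathcal V(\zeta)+\varepsilon,\qquad\mathcal V(\zeta)=\int_{X_\infty}e^{-\theta_\zeta}\MA(\FS).
\end{equation}
Both sides are holomorphic in $\zeta$, so the same holds for their derivatives.

As in Lemma \ref{compare}, H\"ormander's estimate and (\ref{v0}) give $\zeta$ with $\|v_0-v_\zeta\|_{\FS}\leq C\varrho$. By (\ref{normal}) we may take $\zeta\in\mathfrak a$, at the cost of an error $C\varrho+\varepsilon$. Then (\ref{cln}) gives $\|u+H-f_\zeta\|\leq C\varrho+\varepsilon$. This function is bounded and has mean zero, and $\MA(\phi_t)=e^u\nu$. So (\ref{tz}) implies
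$$\mathcal V(\zeta)=e^{-H}+O(\varrho^2)+\varepsilon,\qquad|d\mathcal V(\zeta)|\leq C\varrho+\varepsilon .$$

If $t$ is large and $\varrho$ is small, then $\zeta$ is near $\Lambda$, because $\nabla u\to v_\Lambda$ on the regular part. The function $\mathcal V$ is conjugation invariant, and every element near $\Lambda$ is conjugate, by a small element, to an element of $\g$. On $\g$ the point $\Lambda$ is a nondegenerate critical point of $\mathcal V$, with value $e^{-H_\infty}$. Hence $|\mathcal V(\zeta)-e^{-H_\infty}|\leq C|d\mathcal V(\zeta)|^2$, and so
$$h\leq-C\dot h+\varepsilon .$$
This also holds trivially when $\varrho$ is not small. Thus $h\leq Ce^{-ct}$. By (\ref{speed}), $d_2(x(t),x(0)^t)\leq C$ for large $k$. Then (\ref{supbound}) bounds $\phi_t-\FS(e^{t\Lambda})$. This completes the proof of Theorem \ref{main}.

\section{Dependence on the initial metric}

\begin{proof}[Proof of Theorem \ref{two}]
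Join $\phi_0$ to $\phi_0'$ by a segment, and let $\phi_t^a$, $0\leq a\leq1$, be the resulting flows. Keep the algebraic data of Section 3 fixed. The proof of (\ref{rough}) did not use (\ref{gt}) for the flow being estimated. It used only the value of $H_\infty$, Perelman's bound and the Sobolev inequality. So (\ref{rough}) holds uniformly in $a$. Since $\int_t^{2t}\varrho\leq\sqrt{th(t)}$, we get $\int_0^\infty\varrho\leq C$.

Let $w=\p_a\phi_t^a$, minus its mean for $\nu$. Up to a function of $t$, we have $\dot w=\Delta w+w$. Also $\dot\nu=-(u+H)\nu$. Let $\mathcal P$ be the nonnegative form $\langle(\Box-1)\cdot,\cdot\rangle$ on functions modulo constants. Then $n(t)=\int w^2\nu$ satisfies
$$\dot n=-2\mathcal P(w,w)+\mathcal P(w^2,u)\leq-2\mathcal P(w,w)+2\varrho\osc(w)\sqrt{n+\mathcal P(w,w)}.$$
The right side is at most $C\varrho\osc(w)^2$. Parabolic Moser iteration gives $\osc(w(t))^2\leq Cn(t-1)$. By Gronwall's inequality $n$ is bounded, and hence so is $\osc w$. Integrating in $a$ bounds $\osc(\phi_t-\phi_t')$. Finally, $L(\phi_t)$ and $L(\phi_t')$ are bounded.
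\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The points $e^{t\Lambda+(\log t)\xi}X$ tend to $0$. Apply the proof of Lemma \ref{rays}(1) to them, with $\xi$ in place of $\eta$. By (\ref{expansion}), the norm of $s$ is, up to a factor $t^{o(1)}$, the largest term in its expansion in standard monomials, each weighted by $e^{-t\Lambda-(\log t)\xi}$. This gives the formula. It also identifies the graded ring with the quotient by the initial ideal for $(\Lambda,\xi)$, which is the ideal of $X_\infty$. Independence of the initial metric follows from Theorem \ref{two}.

(2) For $s\in H^0(X,-rK_X)$ put $\mathcal Ls=\nabla_{v_0}s+r(u+H)s$. The bounds (\ref{v0}) hold in both cases, and with the gradient estimate they give $\|\bp\mathcal Ls\|\leq C\varrho\|s\|$. So $\mathcal Ls$ is within $C\varrho\|s\|$ of its holomorphic projection $\Xi s$. Integration by parts shows that $\Xi$ is the Toeplitz operator of $(r+1)(u+H)$. Hence, up to scaling, the equation $\dot s_i=\frac12\Xi s_i$ preserves orthonormality.

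The operator $\mathcal L$ extends to a derivation, so it kills the equations of $X$. Thus the image of $X$ moves in the Hilbert scheme with speed at most $C\varrho$. By Theorem \ref{main}, $\int_t^\infty\varrho\leq Ct^{-1/2}$. The limit is a copy of $X_\infty$, because these bases differ from $e^{t\Lambda}g_t\sigma$ by matrices in a compact subset of $GL(E)$.
\end{proof}

We end with two remarks.
\begin{enumerate}
\item[(1)] The vector $\xi$ is the direction of fastest decay of $\ell$, in analogy with Kempf's optimal one-parameter subgroup. In the setting of \cite{Lam} it is the first term of the iterated balancing filtration. We do not know whether this remains true for singular $X_\infty$, where the singularities contribute to $\ell$.
\item[(2)] We have not determined the $o(\log t)$ term in case (I). By Theorem \ref{two} it is canonical up to a bounded error. In view of \cite{Lam}, one may ask whether it is always a finite sum of iterated logarithms.
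\end{enumerate}

\end{document}
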